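\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title[Independent clusters are not quasi-isometric]{Independent supercritical percolation clusters in dimension at least three are not quasi-isometric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider two independent Bernoulli bond percolations on $\Z^d$ with the same parameter, and give each infinite cluster its own graph metric. Ab\'ert asked, for a general Cayley graph, whether two such clusters are almost surely quasi-isometric.

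We show that for every $d\ge3$ and every $p\in(p_c,1)$ they almost surely are not. The obstruction comes from rare finite patterns, built from chains of long cycles which are not sums of short ones. A quasi-isometry can usually shrink a rare pattern into a much more common one. We prevent this by stretching the chains between pieces of subdivided expanders, whose volume no quasi-isometry can reduce by more than a fixed factor.
\end{abstract}

\maketitle

\section{Introduction}

Is any randomness left in an infinite percolation cluster when we look at it only up to bounded distortion? Two samples share all of their almost sure large-scale properties, so one might guess that they have the same coarse geometry. In 2003, Ab\'ert asked whether this is so: given a Cayley graph, are the infinite clusters of two independent bond percolations almost surely quasi-isometric? (See Peled \cite{Peled} for the history of the question.) The goal of this paper is to answer the question on $\Z^d$ for all $d\ge3$.

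More precisely, a map $f:X\to Y$ between connected graphs with graph metrics $D$ is a \emph{$K$-quasi-isometry} if every vertex of $Y$ is within distance $K$ of $f(X)$ and
\[
K^{-1}D(x,x')-K\le D(f(x),f(x'))\le K D(x,x')+K\qquad\text{for all }x,x'\in X.
\]
We call $X$ and $Y$ \emph{quasi-isometric} if such a map exists for some $K$.

\begin{thm}\label{main}
Let $d\ge3$ and $p_c(\Z^d)<p<1$. Let $X$ and $Y$ be the infinite clusters of two independent Bernoulli bond percolations on $\Z^d$ with parameter $p$. Then almost surely $X$ and $Y$ are not quasi-isometric.
\end{thm}

In particular, no deterministic graph is quasi-isometric to $X$ with positive probability.

Let us explain where one should look for an obstruction. Gorski \cite{Gorski} shows that chains can be pushed into a supercritical continuum cluster with logarithmic error, and deduces that the cluster has no spurious first homology above the logarithmic scale. He also shows that below this scale, irreducible cycles can be planted by hand, attached to the giant component, and found by independent trials. Our patterns also contain planted irreducible cycles, and we follow them through a quasi-isometry by approximating paths. The difficulty is that the mere presence of such cycles distinguishes nothing, since both clusters contain every finite pattern. We must compare how often patterns and their distorted copies occur.

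\subsection{Proof outline}

We assume that $X$ and $Y$ are quasi-isometric and seek a contradiction. A family of patterns of total probability $\pi$ has a member within distance about $\pi^{-1/d}$ of the origin, and $Y$ must then contain a copy of that particular member at a comparable distance. So the copies of a single member must be about as likely as the whole family (Section \ref{sec:transfer}).

In Sections \ref{sec:strands} and \ref{sec:gain} we turn this into a gain in probability. A \emph{strand} is a piece of the cluster attached to the rest only at its two ends. If a strand runs alongside the rest of the cluster, we can join the two at a sparse set of places, creating a chain of cycles whose lengths range over many scales. A quasi-isometry must roughly respect these scales, and the joins can be cut again in the image. It follows that the images of such strands are exponentially more likely than the strands themselves. If we could repeat this often enough, we would reach a probability greater than one.

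To repeat it we need strands which cannot be shortened. In Section \ref{sec:units} we use expanders to build a material with a guaranteed volume. Its most likely form may be packed solid, leaving nothing to join to, so we use it only to take up space. We stretch a small number of further strands through open space between its parts (Sections \ref{sec:lines} and \ref{sec:pattern}). A degree argument shows that the material is very unlikely to come near these strands in the image. Section \ref{sec:proof} then shows that a certain energy, which is bounded below, decreases by a fixed amount each time we apply a quasi-isometry.

\subsection{Related work}

Most work on Ab\'ert's question concerns random subsets with the ambient metric. Peled \cite{Peled} gave quantitative bounds for Poisson processes on the line, and Basu and Sly \cite{BS} proved that two such processes are quasi-isometric. Basu, Sidoravicius and Sly \cite{BSS} extended their multi-scale method to planar random fields. In the other direction, Li, Yu and Zheng \cite{LYZ} proved that independent random subsets of a product of two trees are not quasi-isometric, using higher-rank rigidity. They also report positive results announced by Athreya and Troscheit for Galton--Watson trees. No such rigidity is available in $\Z^d$.

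The incompressibility of expanders goes back to Kolmogorov and Barzdin \cite{KB}. Our degree argument is a form of coarse invariance of domain, as in Farb and Schwartz \cite{FS}, and the production of cut vertices is in the spirit of Kesten's pattern theorem \cite{Kesten}. Much finer results on long finite clusters than we need appear in \cite{AK,FH}; we do not use them.

\section{Notation and some facts about supercritical percolation}

Fix $d\ge3$ and $p\in(p_c,1)$. Distances are Euclidean unless we say otherwise. The \emph{open distance} $D$ is the graph distance along open edges, so $D(x,y)\ge|x-y|$. Constants $c,C>0$ depend only on $d$ and $p$, while $c_K,C_K$ may also depend on $K$. All of them may change from line to line.

We often compare events by surgery. If each configuration in $A$ gives at least $N$ configurations in $B$ by changing at most $n$ edges, and each configuration in $B$ arises at most $N'$ times, then $N\Prob(A)\le C^nN'\Prob(B)$. We also use the following standard facts; see \cite{Grimmett} for background.

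\begin{enumerate}
\item[(F1)] For some $w$, each vertex of the slab $\{|x_1|\le w\}$ lies on an infinite open path in the slab with probability at least $c$ \cite{GM}.
\item[(F2)] We have $\Prob(t\le D(x,y)<\infty)\le Ce^{-ct}$ for $t\ge C|x-y|$ \cite{AP,GaMa}. The infinite cluster is unique, and it misses a given ball of radius $t$ with probability at most $Ce^{-ct}$.
\item[(F3)] Partition $\Z^d$ into blocks of side $b$. Call a block \emph{good} if every open path of diameter $b$ starting in it is joined, by open edges within distance $5db$ of the block, to each of the $3^d$ surrounding blocks. The probability of this tends to $1$ as $b\to\infty$ \cite{Pisztora}.
\item[(F4)] For $\delta>0$, the probability that a box of side $n$ contains two clusters of the box, each with at least $\delta n^d$ vertices, is at most $e^{-c(\delta)n^{d-1}}$ for large $n$ \cite[Theorem 1.2]{Pisztora}.
\end{enumerate}

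A first moment bound using (F2) gives
\begin{equation}\label{ball}
\Prob\big(\#\{x:D(0,x)\le t\}\ge ct^d\big)\ge c .
\end{equation}

Fix a large $b$. For a finite cluster $T$ of diameter at least $2b$, let $\partial T$ be the set of blocks which meet $T$ and are adjacent to the infinite component of the blocks not meeting $T$. For smaller clusters put $\partial T=\emptyset$. The set $\partial T$ is connected when diagonal steps are allowed \cite{Timar}. If $T$ is large, every axis-parallel half-line of blocks starting at a block which meets $T$ contains a block of $\partial T$. Hence $\operatorname{diam}T\le C(|\partial T|+1)$.

\begin{lemma}\label{boundary}
The probability that given vertices $x_1,\dots,x_n$ lie in distinct finite clusters $T_1,\dots,T_n$ with $\sum_i|\partial T_i|\ge u$ is at most $e^{Cn-cu}$.
\end{lemma}

\begin{proof}
No block of $\partial T_i$ is good, and a block meets at most $b^d$ clusters. So if the sum equals $u$, the union of the $\partial T_i$ consists of $v\ge u/b^d$ bad blocks. Each nonempty $\partial T_i$ has a block on the half-line from $x_i$ in direction $e_1$, at most $|\partial T_i|$ steps away. There are at most $C^ne^{u/b^d}$ choices for these blocks, and then at most $2^nC_d^v$ choices for the union, where $C_d$ does not depend on $b$. Since goodness has finite range, a given union is bad with probability at most $\eps_b^v$, where $\eps_b\to0$ as $b\to\infty$. Now sum over $v$ and $u$.
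\end{proof}

\section{Rare patterns must have likely copies}\label{sec:transfer}

The event that $X$ and $Y$ are quasi-isometric is invariant under translating either configuration, so it has probability $0$ or $1$. \emph{From now on we assume that it has probability $1$.}

A \emph{pattern} is a configuration $\omega$ in a cube $Q$ in which every edge on the surface of $Q$ is open. Let $o$ be a fixed corner of $Q$. A configuration on $\Z^d$ is a \emph{copy} of $\omega$ if, for some extension of $\omega$ in which $o$ lies in an infinite cluster, there is a $K$-quasi-isometry $f$ from that cluster to an infinite cluster of the configuration with $f(o)=0$.

\begin{lemma}\label{transfer}
There is a $K$ such that every set $\cF$ of patterns in a cube $Q$ satisfies
\[
\Prob(\cF)\le C_K|Q|^d\max_{\omega\in\cF}\Prob(\text{the configuration is a copy of }\omega).
\]
\end{lemma}

\begin{proof}
Let $\pi=\Prob(\cF)$. Place $\lceil1/\pi\rceil$ disjoint translates $Q_i$ of $Q$, not containing $0$, within distance $\varrho=C(|Q|/\pi)^{1/d}$ of $0$. Let $G_i$ be the event that the first percolation shows a member of $\cF$ in $Q_i$, and let $H_i$ be the event that $0\in X$ and $D(0,Q_i)\le C\varrho$. Once the surface of $Q_i$ is open, $H_i$ does not depend on the interior of $Q_i$. So the FKG inequality and (F2) give $\Prob(H_i\mid G_i)\ge\Prob(H_i)\ge c$. The $G_i$ are independent, so by the second moment method some $G_i\cap H_i$ occurs with probability at least a constant $c_*$.

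Choose $K$ so that, with probability at least $1-c_*/2$, some $K$-quasi-isometry $X\to Y$ sends the vertex of $X$ nearest to $0$ to within distance $K$ of $0$. Then with probability at least $c_*/2$, the pattern in the first successful $Q_i$ has a copy in $Y$ based within distance $C_K(\varrho+|Q|)$ of $0$. Condition on $X$ and take a union bound over the base point.
\end{proof}

We fix this $K$ for the rest of the paper.

\section{Approximation of strands across a quasi-isometry}\label{sec:strands}

A \emph{wiring} of a configuration consists of the following.
\begin{itemize}
\item \emph{Hubs}, which are disjoint finite connected open subgraphs.
\item \emph{Strands}, which are finite connected open subgraphs, disjoint from each other and from the hubs. Each strand has two \emph{terminals}, joined to two different hubs by open edges called \emph{gates}. Its \emph{spine} is a fixed shortest open path in the strand between the terminals.
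\item \emph{Feet}, which are spine vertices that separate the two terminals within their strand.
\end{itemize}
We require that no open edge leave a strand except for its gates and edges at its feet. Hubs may be attached to the rest of the configuration in any way.

Let $f:X\to Y$ be a $K$-quasi-isometry, and choose $\bar f:Y\to X$ with $D(f\bar f(y),y)\le K$. We approximate a path $\gamma$ of $X$ by the walk $f_\#\gamma$ which joins the images of consecutive vertices by geodesics of $Y$. There is $K_1=K_1(K)$ such that $\bar f$ sends neighbours to points at open distance at most $K_1$, and sends $f_\#\gamma$ to within open distance $K_1$ of $\gamma$. Fix $\kappa\ge2K$ such that $D(y,f(x))>\kappa$ implies $D(\bar f(y),x)>2K_1$. Then fix $\kappa_0$ much larger than $K\kappa$.

\begin{lemma}\label{extract}
Suppose $X$ contains a wiring in which distinct hubs are at open distance at least $\kappa_0$, and feet are at distance at least $\kappa_0$ from each other and from the hubs. By closing edges within distance $C_K$ of the images of hubs and feet, we obtain from $Y$ a configuration with a wiring which has the same incidences and no feet, and which satisfies the following.
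\begin{enumerate}
\item[(a)] The new hub corresponding to $A$ is the set of vertices within open distance $\kappa$ of $f(A)$. The new strand corresponding to $T$ lies within distance $C_K$ of $f(T)$, and its spine is at most $C_K$ times as long as that of $T$.
\item[(b)] For each foot $z$ there is a vertex $z'$ of the new spine within distance $C_K$ of $f(z)$. If two feet are $v$ steps apart on a spine, the corresponding vertices are at most $C_Kv$ steps apart on the new spine.
\item[(c)] If an open path $\gamma$ avoids the strands and stays at distance at least $\kappa_0$ from the feet, then $f_\#\gamma$ remains open and avoids the new strands.
\end{enumerate}
\end{lemma}

We call the resulting configuration the \emph{extraction} of $Y$.

\begin{proof}
Consider the open-distance $\kappa$-neighbourhoods of the images of the hubs and of the feet. We call these \emph{balls}; they are disjoint and non-adjacent. For $y$ outside the balls, let the \emph{side} of $y$ be the component of $X\setminus(\text{hubs}\cup\text{feet})$ containing $\bar f(y)$. Two vertices outside the balls which are joined by an open edge have the same side. Each side either lies in a strand or avoids all strands.

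For each strand, apply $f_\#$ to its spine together with its gates. Keep the part of this walk between its last visit to the ball of the first hub and its next visit to the ball of the second. Call this part the \emph{core}, and declare its first and last edges to be the new gates. A short path in $X$ which leaves a strand at a foot cannot reach another foot or a hub. Hence the core meets no other balls except those of the strand's own feet, it passes through all of these, and it visits the ball of a foot only during the $C_K$ steps around the image of that foot. Its other interior vertices have sides in the strand.

Close every edge at the ball of a foot which is not in a core. Close every edge from the ball of a hub to a vertex whose side lies in a strand, except for the new gates. The new strand is the component of the core once the gates are removed. It consists of core vertices and of vertices whose sides lie in the old strand, which gives (a).

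The ball of a foot $z$ is adjacent only to sides which are adjacent to $z$ in $X$. Since $z$ separates the old terminals, every path between the new terminals meets this ball, and it does so on the core. Distances along the new spine are at most distances along the core, so (b) follows. Finally, the walk in (c) avoids the balls of the feet, and none of its vertices has a side in a strand. So none of its edges is closed.
\end{proof}

\section{Joining strands to the cluster at many scales}\label{sec:gain}

In this section $R\to\infty$ with all other constants fixed. Let $\cE$ be a set of patterns in a cube of side $O(R)$. Suppose each carries a wiring as in Lemma \ref{extract}, connected to the surface of the cube, whose hubs have $o(R^d/\log R)$ vertices in total. Suppose that the feet, and the open edges leaving the strands at them, do not depend on the pattern. Let $\cK$ be a fixed set of vertices which never meets the strands. The \emph{frame} is the set of vertices joined to $\cK$ or to a hub by an open path avoiding the strands.

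The \emph{layer} of a spine vertex $z$ is the set of vertices of its strand which are at the same distance as $z$ from the first terminal, measured within the strand. We call $z$ a \emph{handle of depth $h$} if
\begin{enumerate}
\item[(i)] some lattice path of length at most $h$ joins $z$ to the frame, and its interior avoids the frame and all spines; and
\item[(ii)] either $z$ separates the terminals, or its layer has at most $h$ vertices.
\end{enumerate}
To \emph{decorate} at $z$, open the path in (i) and close the other edges at its interior vertices. If $z$ does not separate the terminals, also close all edges from its layer to the next one, except the edge of the spine. This leaves the spines and the frame intact, and makes $z$ a foot. A \emph{decorated pattern} is one obtained by decorating at handles which are at distance at least $\kappa_0+3h$ from each other, from the hubs and from the original feet.

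The following proposition is the only source of gain in the paper.

\begin{prop}\label{gain}
For all $a,h>0$ there is $\alpha=\alpha(a,h,K)>0$ with the following property. Let $V$ be of order $R^d$. Suppose that in each $\omega\in\cE$ we are given at least $aV$ handles of depth $h$, on strands whose spines have total length at most $V$. Suppose that these strands carry all the feet, and that there are at most $\alpha V$ feet. Let $\cE'$ be an event containing the extraction of every copy of every pattern decorated at given handles. Then
\[
\Prob(\cE)\le e^{-\alpha V+o(R^d)}\,\Prob(\cE').
\]
\end{prop}

The idea is to choose the gaps between decorations with log-uniform sizes up to $S$. There are about $(\log S)^k$ essentially different ways to do this with $k$ gaps, and a copy of one of them is compatible with only $C^k$ of the others.

\begin{proof}
In this proof, constants may depend on $a$, $h$ and $K$, but not on the large integer $S$ chosen at the end.

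\emph{Choosing the decorations.} For small $\alpha$ we can select $G=\lceil cV\rceil$ of the given handles which are separated as required. Concatenate the spines, and let $P_1<\dots<P_G\le V$ be the positions of these handles. Put $k=\lfloor G/2S\rfloor$. Given $(n_1,\dots,n_k)\in\{1,\dots,S\}^k$ and an offset $g_0\le G/2$, set $g_i=g_{i-1}+n_i$ and $v_i=P_{g_i}-P_{g_{i-1}}$. The average of $v_i$ over $g_0$ is at most $Cn_i$. So for some offset $\sum v_i/n_i\le Ck$, and therefore $\prod v_i\le C^k\prod n_i$. We decorate at the handles $g_0,\dots,g_k$ for this offset.

The sum of $\prod_i n_i^{-1}$ over all sequences is at least $(\log S)^k$. Hence there is $\Pi$ such that at least $\Pi(\log S)^k/(k\log_2S+1)$ sequences have product in $[\Pi,2\Pi)$. Let $\cF$ be the set of patterns obtained from $\cE$ using these sequences.

\emph{Recovering the original pattern.} We claim that each member of $\cF$ arises at most $C^ke^{o(R^d)}$ times. There are $e^{o(R^d)}$ ways to specify the gates and the number of decorations on each strand. Delete the gates and the edges leaving the strands at the original feet. For a given strand, call its second terminal, the outer ends of all gates and the vertices of $\cK$ \emph{targets}.

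The first decorated handle separates the first terminal from the targets. From this handle there are two otherwise disjoint paths to the targets, one along the spine and one through the frame. So it is the last vertex separating the first terminal from the targets, and it is determined by the configuration. We specify its path (i), in one of boundedly many ways, delete that path, and repeat from this handle. In this way we find all decorated handles.

Now restore the edges around the paths (i). Then restore the edges between layers by a breadth-first search from each first terminal; information is needed only at the at most $h$ vertices of each modified layer. This proves the claim, and so
\[
\Prob(\cF)\ge C^{-k}\,\Pi\,(\log S)^k\,e^{-o(R^d)}\,\Prob(\cE).
\]

\emph{Counting copies.} Fix a member of $\cF$. A copy of it is recovered from its extraction as follows. Specify the new gates and the edges closed near the hubs, in $e^{o(R^d)}$ ways. This determines the new spines. Next specify the vertices $z'$ of Lemma \ref{extract}(b). For the first decoration on each strand there are $O(R^d)$ choices, and for a later one there are at most $Cv_i$. For the original feet there are at most $\sum_{j\le\alpha V}\binom{CV}{j}$ choices in all. Finally specify the boundedly many edges closed near each $z'$. If $\alpha$ is small in terms of $S$, the probability of a copy is therefore at most $C^k\,\Pi\,e^{o(R^d)}\,\Prob(\cE')$.

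By Lemma \ref{transfer}, $(\log S)^k\Prob(\cE)\le C^ke^{o(R^d)}\Prob(\cE')$. Choose $S$ with $\log S\ge eC$, and then $\alpha$ with $\alpha V\le k$.
\end{proof}

\section{Existence of an incompressible material}\label{sec:units}

Let $R_0\to\infty$ through even integers, and put
\[
R=R_0^{2d},\qquad m=R_0^{d-1},\qquad t=\lceil\log R_0\rceil .
\]
Fix a $3$-regular expander on $m$ vertices, with expansion constant independent of $m$. Let $H(s)$ be the graph on $\{1,\dots,s\}^d\times\{1,\dots,m\}$ in which each \emph{cell} $\{u\}\times\{1,\dots,m\}$ carries a copy of the expander, and $(u,i)$ is joined to $(u',i)$ whenever $u$ and $u'$ are neighbours. For $s\ge t$ its diameter is at most $Cs$.

Each quasi-isometry will cost us one of $J$ \emph{levels}, where $J$ is a constant chosen later. For $0\le j\le J$ let $s_j=t^{2(J-j)+1}$. Choose constants with $\ell_J=\kappa_0$, $\ell_j=C_K\ell_{j+1}$, $L_0=C$ and $L_{j+1}=C_KL_j$, where $C$ and $C_K$ are large. The \emph{walls} of level $j$ are the vertices with a coordinate divisible by $ts_jR_0$, or a translate of this set. The components of their complement are the \emph{cubes} of level $j$.

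A cube of level $j$ \emph{holds $n$ units} if the configuration restricted to it has a wiring without feet such that:
\begin{itemize}
\item the hubs and strands form $n$ disjoint copies of $H(s_j)$, called \emph{units};
\item each hub has at most $L_j$ vertices, and is at open distance at least $\ell_j$ from the other hubs and at distance at least $\ell_j$ from the walls;
\item each spine has length at most $L_jR_0$;
\item some set of at most $R_0^{d-2^{-j-1}}$ open edges outside the strands, called the \emph{scaffold}, joins a hub of every cell to the boundary of the cube.
\end{itemize}
Let $\pi_j(n)$ be the probability of this event. We give each cell \emph{mass} $R_0^d$.

The hubs and spines of a cell form a subgraph of $\Z^d$ with the expander as a minor, so this subgraph has treewidth at least $cm$. A subgraph of $\Z^d$ with $N$ vertices has treewidth at most $CN^{1-1/d}$, by the separator theorem \cite{MTTV}. The hubs contribute only $o(R_0^d)$ vertices, so
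\begin{equation}\label{volume}
\text{the spines of each cell have at least $cR_0^d$ vertices, with $c$ independent of the level.}
\end{equation}

Conversely, $H(s)$ can be drawn with disjoint paths of length between $R_0$ and $CR_0$ in a box of side $CsR_0$, together with a scaffold using $CR_0$ edges per cell. This is the construction of \cite{KB}. One gives each cell a box of side $CR_0$ and runs its wires in boundedly many bundles with cross-section $\{1,\dots,R_0\}^{d-1}$. Any permutation of a bundle is a product of $CR_0$ rounds of disjoint swaps of neighbours \cite{ACG}, and since $d\ge3$ a round fits in a slab of bounded thickness once the wires are spaced apart. Prescribing all edges of this drawing gives
\begin{equation}\label{explicit}
\pi_0(1)\ge e^{-C(s_0R_0)^d},\qquad\text{with $C$ independent of $J$.}
\end{equation}

A \emph{state} of level $j$ is a choice of walls, together with numbers $n_Q$ of units for finitely many cubes $Q$. Its mass is the total mass of these units. Given a configuration which realizes a state, we \emph{assemble} it by opening the walls. We close each edge from a wall to a strand, and open all other edges from a wall to a cube. In a region of side $O(R)$ this changes $o(R^d)$ edges, and there are only $e^{o(R^d)}$ states.

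\begin{lemma}\label{cut}
Consider a pattern of side $O(R)$ assembled from a state of level $j<J$ and mass $M$. Allow it to have further strands, and to be decorated, provided that all feet are at distance at least $\ell_j$ from the hubs, scaffolds and walls. Then the extraction of any copy realizes a state of level $j+1$ and mass $M-o(R^d)$. Its units are parts of the new units given by Lemma \ref{extract}, and they contain all but $o(R^d)$ of the new units' spine vertices.
\end{lemma}

\begin{proof}
By Lemma \ref{extract}(a), the new hubs and spines satisfy the size and separation bounds of level $j+1$. Split each copy of $H(s_j)$ into copies of $H(s_{j+1})$, forgetting the strands between them. The hubs and spines of each such copy have diameter $O(s_{j+1}R_0)$. So for uniformly shifted walls of level $j+1$, only a fraction $O(1/t)$ of them come near a wall on average, and we discard those.

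By Lemma \ref{extract}(c), the image of the old scaffolds and walls is open and avoids the new strands. It is connected and too large to fit in a cube, so it serves as a scaffold in every new cube. It has $O(R^dR_0^{-2^{-j-1}})$ edges. Hence the cubes in which it is too large have total volume $o(R^d)$, and by \eqref{volume} they hold mass $o(R^d)$. We discard these as well. The last assertion holds because all spines have length $O(R_0)$.
\end{proof}

The next lemma finds a range of levels over which the cost per unit of mass hardly changes. It also shows that this cost is attained at a density which is bounded below.

\begin{lemma}\label{price}
There is $\varrho_0>0$, depending only on $d$ and $p$, with the following property. For all $I\in\mathbb N$ and $\gamma>0$ there is $J$ such that, for all large $R_0$, there are $j\le J-I-2$ and $\psi\in[0,C]$ satisfying:
\begin{enumerate}
\item[(a)] $\pi_{j'}(n)\le\exp\big(-(\psi-\gamma)\,n(s_{j'}R_0)^d\big)$ for all $n$ and all $j\le j'\le j+I+2$;
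\item[(b)] $\pi_{j+1}(n)\ge\exp\big(-(\psi+2\gamma)\,n(s_{j+1}R_0)^d\big)$ for some $n\ge\varrho_0t^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi_j=\min_{n\ge1}-\log\pi_j(n)/(n(s_jR_0)^d)\ge0$. By \eqref{explicit}, $\psi_0\le C$. Start at $j=0$, and move to a level $j'\in(j,j+I+2]$ whenever $\psi_{j'}<\psi_j-\gamma$. This stops after at most $C/\gamma$ moves. We take $\psi=\psi_j$ at the final level, which gives (a).

Take a cube of level $j$ attaining the minimum, with mass $M$, and assemble it. After closing the gates, its $O(M/R_0)$ strands are distinct finite clusters. Their terminals can be specified in $e^{o(M)}$ ways. So by Lemma \ref{boundary}, with probability at least $e^{-\psi M-o(M)}$ the cube holds these units and the diameters of the strands sum to at most $CM$.

On this event there is an index $i$ such that the hubs $(u,i)$ of neighbouring cells are at average distance at most $CR_0$. Represent each cell by a vertex of this hub. Divide each unit into subgrids of side $t'=\lfloor t/A\rfloor s_{j+1}$, ignoring a remainder of relative size $o(1)$. Joining pairs of cells by coordinate paths shows that two cells of a subgrid are at average distance at most $Ct'R_0$. Choose the constant $A$ large. Then uniformly shifted walls of level $j+1$ separate at most one percent of such pairs on average.

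Split the units and discard those near the walls, as in Lemma \ref{cut}. For a suitable shift we lose only $o(M)$ of the mass, and at least half of $M$ lies in cubes holding mass at least $(t'R_0)^d/4$. Call these cubes \emph{dense}. The old scaffold and walls provide the new scaffolds.

There are $e^{o(M)}$ possible resulting states, so one of them has $\prod_Q\pi_{j+1}(n_Q)\ge e^{-\psi M-o(M)}$. Writing $M_Q$ for the mass in $Q$, we get
\[
\sum_Q\big(-\log\pi_{j+1}(n_Q)-(\psi-\gamma)M_Q\big)\le\gamma M+o(M).
\]
All terms are nonnegative by (a). So some dense cube has its term at most $3\gamma M_Q$, which proves (b) with $\varrho_0=A^{-d}/5$.
\end{proof}

\section{Long strands in open space}\label{sec:lines}

Let $W(x)$ be the probability that $0$ and $x$ lie in the same finite cluster. For $x\in\R^d$ put
\[
\tau(x)=\liminf_{n\to\infty}-n^{-1}\log W([nx]),
\]
where $n$ is real and $[\,\cdot\,]$ rounds to the lattice. Adding an isolated path to a cluster shows that $W(x')\ge e^{-C|x-x'|}W(x)$. Together with Lemma \ref{boundary}, this shows that $\tau$ is homogeneous and Lipschitz, that $c|x|\le\tau(x)\le C|x|$, and that
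\begin{equation}\label{tau}
W(x)\le e^{-\tau(x)+o(|x|)}\qquad\text{as }|x|\to\infty .
\end{equation}
We need strands which nearly attain this bound and have many handles. It is essential that the constant $c_0$ below does not depend on $\eta$.

\begin{lemma}\label{segment}
There is $c_0>0$ with the following property. Let $\theta$ be a unit vector with $\theta_1\ge d^{-1/2}$, and let $\eta>0$. For some $\lambda$, all large $\rho$, and all $x\in\Z^d$ with $|x-\rho\theta|\le d$, the following hold with probability at least $e^{-\tau(x)-\eta\rho}$.
\begin{enumerate}
\item[(a)] The cluster $T$ of $0$ contains $x$ and lies within distance $\lambda$ of the segment $[0,x]$. Its vertices other than $0$ and $x$ have first coordinate strictly between $0$ and $x_1$.
\item[(b)] $D(0,x)\le\rho/c_0$.
\item[(c)] At least $c_0\rho$ vertices of $T$ separate $0$ from $x$ and have a neighbour joined to distance $2\lambda$ from $[0,x]$ by an open path. This path avoids $T$ and also has first coordinate strictly between $0$ and $x_1$.
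\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cS$ be the event in (a). We first show that $\Prob(\cS)\ge e^{-\tau(x)-C\eta\rho}$; replacing $\eta$ by a small multiple then gives the stated exponent.

Choose a large $n$ such that $y=[n\theta]$ has $W(y)\ge e^{-(\tau(\theta)+\eta)n}$. By Lemma \ref{boundary}, at least half of this probability comes from clusters with $|\partial T|\le Cn$. Every vertex of such a cluster is within distance $Cn^{1/(d-1)}$ of $\partial T$, so the cluster is covered by $Cn^{1/3}$ boxes of side $n^{2/3}$. For two such clusters, only $Cn^{2/3}n^{2d/3}=o(n^d)$ translations bring one next to the other.

Given a sequence of such clusters, we can therefore place the $i$th at $[in\theta]+\xi_i$, with $|\xi_i|\le\eta n$, so that no two are adjacent. Indeed, each can meet only boundedly many of its predecessors. We use those $i$ for which $in\theta$ lies along $[0,x]$ at distance at least $Cn$ from its ends. The probability that the placed sets are all clusters is the product of their probabilities, and fixing the offsets costs a factor $n^{-C}$ for each cluster. Now join consecutive clusters by paths of length at most $C\eta n$, and join the first and last to $0$ and $x$. Close all other edges at these paths, except those belonging to the clusters. This proves the bound on $\Prob(\cS)$, with $\lambda=Cn$.

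In particular $\Prob(\cS)\ge e^{-C\rho}$. By Lemma \ref{boundary}, $|\partial T|\le C\rho$ with conditional probability at least $1/2$. If a layer of blocks orthogonal to $e_1$ contains $v$ blocks of $\partial T$, then it contains at most $v^{d-1}$ blocks meeting $T$. So for at least half of the integers $u\in(w,x_1-w)$, the slab $\{z:|z_1-u|\le w\}$ contains at most $C$ vertices of $T$.

In such a slab, close a maximal set of edges subject to $0$ and $x$ remaining connected. Afterwards every vertex of the cluster in the slab separates $0$ from $x$. The surgery preserves $\cS$, changes boundedly many edges, and is boundedly many to one: we can undo it by exploring from $0$, needing information only at the vertices in the slab. Hence, given $\cS$, the expected number of $u$ for which all vertices of $T$ in the slab separate $0$ from $x$ is at least $c\rho$.

Given $T$, the edges with no endpoint in $T$ are independent. Extend them to an independent percolation. By (F1), with probability at least $c$ this has an infinite open path in the slab starting from a vertex of $T$. The part after its last visit to $T$ is a path as in (c). So the expected number of vertices as in (c) is at least $c\rho$, and at most $C\rho$ of the values $u$ can contribute. Thus (c) holds with conditional probability at least $c$. Finally, by (F2), the failure of (b) has probability $o(\Prob(\cS))$ if $c_0$ is small.
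\end{proof}

\section{Keeping the lines apart from everything else}\label{sec:pattern}

\subsection{The energy of a state}

Each of the constants
\[
I,\quad\eta,\quad\delta_1,\quad\delta_2,\quad\delta_3,\quad\delta_4,\quad g,\quad\delta_5,\quad h,\quad\lambda,\quad\rho,\quad\gamma
\]
is chosen in terms of $K$ and of those before it. The constants $\eta$, $\delta_i$ and $\gamma$ are small, and the others are large. Put $r=\rho^{2d}$ and $\eps=r^{-d}$. We then take $J$, $j$ and $\psi$ from Lemma \ref{price}. Let $\Lambda_i=C_K^i$ and $\Lambda=\Lambda_{I+3}$.

To a state we associate the measure $\mu$ on $\R^d$ which, for each cube $Q$, puts mass $M_Q/R^d$ at the centre of $R^{-1}Q$. Let $|\mu|$ be its total mass. The \emph{energy} of a state of level $j'$ is
\[
U=-R^{-d}\sum_Q\log\pi_{j'}(n_Q)-\psi|\mu|+\eps\,\cI(\mu),\qquad \cI(\mu)=\iint\tau(x-y)\,d\mu(x)\,d\mu(y).
\]
All our states will have $\varrho_0/4\le|\mu|\le C$, and levels between $j$ and $j+I+2$. By \eqref{volume}, $\mu$ has bounded density on macroscopic scales, so $\cI(\mu)\ge c$. By Lemma \ref{price}(a),
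\begin{equation}\label{floor}
U\ge\eps\,\cI(\mu)-C\gamma>0 .
\end{equation}
Filling $[0,R]^d$ with the cubes of Lemma \ref{price}(b) gives a state of level $j+1$ with $|\mu|\ge\varrho_0/2$ and $U\le C_1\eps$, where $C_1$ depends only on $d$ and $p$.

For the rest of this section we fix $1\le i\le I$ and a state of level $j+i$, with $\mu$ supported in $[-\Lambda_i,\Lambda_i]^d$, $|\mu|\ge\varrho_0/3$ and $U\le C_1\eps$.

\subsection{The pattern}

Divide $[-\Lambda R,\Lambda R]^d$ into boxes of side $\delta_1R$. For each pair of boxes fix a segment, called an \emph{axis}, from one to the other. Since $d\ge3$, we can take the axes to be at distance at least $10\delta_2R$ from each other.

We first prune the state. Remove all units in cubes within distance $2\delta_2R$ of an axis. Then remove all units in those boxes of a grid of side $\delta_4R$ which hold mass less than $\delta_4^{d+1}R^d$. This lowers $|\mu|$ by at most $\varrho_0/(20I)$ and raises $U$ by at most $C\gamma$. From now on $\mu$, $U$ and $M=|\mu|R^d$ refer to the pruned state.

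The \emph{cable} of an axis is its $\delta_5R$-neighbourhood. Let $\cE$ be the set of patterns, in a cube of side $O(\Lambda_iR)$, with the following ingredients.

\emph{Units.} The state is realized and assembled. We open the walls of all cubes which do not meet a cable.

\emph{Lines.} If two $\delta_1R$-boxes have $\mu$-masses $\mu_1$ and $\mu_2$, the inner half of their cable contains $\lfloor2\eps\mu_1\mu_2R^{d-1}\rfloor$ parallel \emph{lines} running along the axis. After a lattice symmetry, the direction $\theta$ of the axis has $\theta_1\ge d^{-1/2}$. Each line is a concatenation of \emph{segments} as in Lemma \ref{segment}, meeting at \emph{junctions}. The junctions of different lines differ by vectors of $\{0\}\times r\Z^{d-1}$. There is room for these lines because $\eps r^{d-1}=1/r$.

\emph{Balloons.} From each interior junction, an open path of length $\eta\rho$ runs in direction $e_2$. The open-distance ball of radius $c\eta\rho$ about its tip, called a \emph{balloon}, has at least $c(\eta\rho)^d$ vertices. By \eqref{ball} this costs a factor $e^{-C\eta\rho}$ for each junction.

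\emph{Plates.} At both ends of each cable, and at intervals of at most $\delta_5R$ along it, we open a hyperplane $\{z_1=\text{const}\}$ containing junctions, out to distance $2\delta_5R$ from the axis. This attaches the lines to the walls.

\emph{Bulk.} Outside the cables and the occupied cubes, the pattern contains all open edges of some configuration $\omega'$ which is typical in the following sense. Let $x^*$ be the vertex of the infinite cluster of $\omega'$ nearest to $x$, and let
\[
t_x=\max\{|y-y^*|+D_{\omega'}(x^*,y^*):y\in x+\{0,1\}^d\}.
\]
We require that, in the cube of the pattern, all $t_x\le(\log R)^2$, that every ball of radius $\delta_3R$ contain at least $c(\delta_3R)^d$ vertices of the infinite cluster, and that
\begin{equation}\label{holes}
\sum_x(t_x+g^2)^d\,\mathbf 1\{t_x>\sqrt g\}\le e^{-g^{1/4}}R^d .
\end{equation}
By (F2) and the ergodic theorem, an independent percolation is typical with probability at least $1/2$.

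We regard each line as a single strand. Its two end junctions are hubs, and its other junctions are feet. Let $L$ be the total length of the axes of all lines. By \eqref{floor} we have $c\le\cI(\mu)\le C$, and so $c\eps R^d\le L\le C\eps R^d$. Multiplying the probabilities of the ingredients gives
\begin{equation}\label{source}
\Prob(\cE)\ge\exp\big(-\psi M-R^dU-C(\eta+\delta_1)\eps R^d\big).
\end{equation}

Let $\cK$ be the set of vertices at distance between $2\lambda$ and $2\lambda+1$ from the axis of some line. By Lemma \ref{segment}(b) and (c), Proposition \ref{gain} applies to the lines with $V=CL$, depth $1$, and $a$ depending only on $d$ and $p$. There are only $CL/\rho$ feet. Let $\cE'$ be the set of extractions of copies of decorated members of $\cE$. Then
\begin{equation}\label{linegain}
\Prob(\cE')\ge e^{\alpha_0\eps R^d}\,\Prob(\cE),
\end{equation}
where $\alpha_0>0$ depends only on $d$, $p$ and $K$.

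In a decorated member of $\cE$, let $u$ and $v$ be vertices of the walls, the lines or the units, or vertices $x^*$ in unoccupied cubes away from the cables. Travelling along plates and walls gives $D(u,v)\le C(|u-v|+\delta_5R)$, because a cube has $o(R)$ vertices. Therefore
\begin{equation}\label{lip}
|f(u)-f(v)|\le C_K(|u-v|+\delta_5R).
\end{equation}
In particular, the images of all these objects lie in $[-\Lambda_{i+1}R,\Lambda_{i+1}R]^d$.

\subsection{The units stay away from the lines}

Strands which run side by side share closed edges, so the lines would be cheaper in the image if units came near them. We now show that this would require a macroscopic amount of some very unlikely structure.

Call $f(x^*)$ a \emph{bulk vertex} if $x$ is at distance between $2\delta_5R$ and $\delta_2R$ from an axis. By Lemma \ref{extract}(c), each bulk vertex is joined to the image of the walls by an open path avoiding the new strands. Call a vertex $y$ a \emph{tear} if there is $y'$ with $|y-y'|\le g^{2/3}$ and $D(y,y')\ge g/(3K)$, such that both $y$ and $y'$ are joined to distance $g$ by open paths. This depends only on edges within distance $2g$ of $y$. By (F2) and Lemma \ref{boundary}, it has probability at most $e^{-c_Kg}$.

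\begin{lemma}\label{degree}
Suppose that in a member of $\cE'$ some unit comes within distance $\delta_3R$ of a line. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] At least $c\delta_4^{d+1}R^d$ spine vertices of units are within distance $g$ of bulk vertices.
\item[(b)] At least $c_K\delta_3^dg^{-2d}R^d$ bulk vertices, at mutual distance at least $5g$, are tears.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be a vertex of an original line whose image is near the unit, and let $B$ be the ball of radius $\delta_2R/2$ about $z$. For lattice points $x$ at distance at least $2\delta_5R$ from the axis, set $\Phi(x)=f(x^*)$. For the others, let $\Phi(x)$ be the image of a nearest vertex of the open walls. Extend $\Phi$ affinely over a triangulation of the lattice.

Let $\cN$ be the image under $\Phi$ of those unit cubes $x+[0,1]^d$ meeting $B$ which have $t_x>\sqrt g$ or lie within distance $3\delta_5R$ of the axis. By \eqref{holes} and \eqref{lip}, the $g^2$-neighbourhood of $\cN$ has volume at most
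\[
N=C_K\big(e^{-g^{1/4}}+\delta_5^{d-1}\big)R^d .
\]
Every point of $\Phi(B)\setminus\cN$ is within distance $C_K\sqrt g$ of a bulk vertex.

Let $B'$ be the ball of radius $3\delta_3R$ about $\Phi(z)$. We claim that some sphere about $z$, of radius between $\delta_2R/4$ and $\delta_2R/2$, has image disjoint from $B'$. Otherwise, by \eqref{lip}, there would be $c\delta_2/\delta_3$ disjoint balls of radius $\delta_3R$ whose vertices $x^*$ are all mapped within distance $C_K\delta_3R$ of $\Phi(z)$. Each of these balls contains $c(\delta_3R)^d$ such vertices, and $f$ is at most $C_K$ to one. This is impossible when $\delta_3$ is small. Let $B_0$ be the ball bounded by this sphere. The degree of $\Phi$ on $B_0$ is the same at all points of $B'$.

Suppose the degree is nonzero, so that $B'\subseteq\Phi(B_0)$. By \eqref{lip}, all units from the same $\delta_4R$-box as our unit are mapped into $B'$. By the pruning and \eqref{volume}, their new spines have at least $c\delta_4^{d+1}R^d$ vertices. This is much more than $N$, so (a) holds.

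Suppose the degree is zero. Let $x$ be within distance $c_K\delta_3R$ of $z$, so that $\Phi(x)\in B'$. We claim that there are $x',x''\in B_0$ with
\[
|x'-x|\le g,\qquad|x'-x''|\ge g,\qquad\Phi(x')=\Phi(x'').
\]
If not, then all preimages of $\Phi(x)$ lie within distance less than $g$ of $x$. Moreover the homotopy
\[
\Phi\Big(x+\frac{u}{1+s}\Big)-\Phi\Big(x-\frac{su}{1+s}\Big),\qquad|u|=g,\quad0\le s\le1,
\]
never vanishes, since the two arguments are at distance $g$. It ends at an odd function of $u$. By Borsuk's theorem \cite{Deimling} the degree is then odd, a contradiction.

Apply the claim to $c_K(\delta_3R/g)^d$ lattice points $x$ at mutual distance at least $3g$. Discard those within distance $2g$ of a unit cube used to define $\cN$, and those with $f(x^*)$ within distance $g^2$ of $\cN$. We discard at most $C_KN$ points, which is less than half. For the rest, $\Phi(x')\notin\cN$. So $x'$ and $x''$ give two bulk vertices at distance at most $C_K\sqrt g$ whose preimages are at distance at least $g/2$. The first of them is a tear, and it remains one after the extraction. Since $f$ is at most $C_K$ to one, we can thin these tears to obtain (b).
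\end{proof}

\begin{lemma}\label{near}
The members of $\cE'$ in which some unit comes within distance $\delta_3R$ of a line have total probability at most $\exp(-\psi M-\beta R^d)$. Here $\beta>0$ does not depend on $\lambda$, $\rho$, $\gamma$ or $J$.
\end{lemma}

\begin{proof}
By Lemma \ref{cut}, these configurations realize a state of level $j+i+1$ and mass $M-o(R^d)$. We may fix the state at a cost of $e^{o(R^d)}$. Its probability is at most $\exp(-\psi M+C\gamma R^d)$. Let $n$ be half the number of tears in Lemma \ref{degree}(b). Then one of the following two cases occurs, where $\beta'>0$ depends only on constants up to $h$.

\emph{Case 1: at least $\beta'R^d$ spine vertices of the state are within distance $h$ of bulk vertices.} Restrict to a cube of side $O(\Lambda R)$, assemble, and let $\cK$ be the walls. The bulk vertices then belong to the frame. On a shortest lattice path from a bulk vertex to a nearby spine, take the first spine vertex and the last frame vertex before it. This produces $\beta'R^d/(Ch^d)$ spine vertices satisfying condition (i) for a handle.

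The strands have at most $C(\Lambda R)^d$ vertices in all. So at most $C(\Lambda R)^d/h'$ spine vertices have layers larger than $h'$. Only $o(R^d)$ are near the hubs, scaffolds or walls. For a large constant $h'$ we may therefore apply Proposition \ref{gain}, with $V=C(\Lambda R)^d$ and with $a$ and the depth depending only on constants up to $h$. By Lemma \ref{cut}, we may take its event $\cE'$ to be that some state of level $j+i+2$ and mass $M-o(R^d)$ is realized. So this case has probability at most $\exp(-\psi M-\alpha V+C\gamma R^d)$.

\emph{Case 2: some $n/2$ tears, at mutual distance at least $5g$, are at distance more than $h$ from the spines, hubs and scaffolds of the state.} Fix the set of these tears. Choose $s\in[3g,h-1]$ so that at most $C(\Lambda R)^d/h$ edges leave its $s$-neighbourhood. The state is still realized if this neighbourhood is deleted. That event is independent of the tears, and closing the edges leaving the neighbourhood shows that its probability is at most $e^{C(\Lambda R)^d/h}$ times that of the state.

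The tears have probability at most $e^{-c_Kgn}$, and their positions can be chosen in at most $(C\Lambda^dR^d/n)^n$ ways. For large $g$ the product of these is at most $e^{-n}$. For large $h$ this case therefore has probability at most $\exp(-\psi M-n/2+C\gamma R^d)$.
\end{proof}

\subsection{The lines stay away from each other}

Call an edge a \emph{contact} if its endpoints lie in two different lines.

\begin{lemma}\label{touch}
Fix $A>0$. If $\rho$ is large, the members of $\cE'$ in which no unit comes within distance $\delta_3R$ of a line, but which have at least $\eta L$ contacts, have total probability at most $\exp(-\psi M-A\eps R^d)$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $K$, $\eta$ and $\lambda$, but not on $\rho$. A segment has at most $C\rho$ vertices, so at least $cL/\rho$ segments have images involved in contacts.

Suppose the images of segments from two different lines touch. Each segment has a balloon within open distance $C\rho$. The images of the two balloons are connected sets of at least $c\rho^d$ vertices, and they survive the extraction by Lemma \ref{extract}(c). They lie in a common box of side $n=C\rho$. They lie in different clusters of this box, because their open distance is at least $cr>n^d$.

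The balloons are disjoint, so such a box contains the images of only boundedly many of them. We thus find $k=cL/\rho$ disjoint boxes in which the event of (F4) occurs. These boxes are far from the units, so they are independent of the state given by Lemma \ref{cut}. They have probability at most $e^{-c\rho^{d-1}k}$. Since $L\ge c\eps R^d$ and $\eps=\rho^{-2d^2}$, their positions can be chosen in at most $\rho^{Ck}$ ways. The product is at most $e^{-c\rho^{d-2}L}$, which suffices as $d\ge3$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We now combine the estimates above to lower the energy.

\begin{prop}\label{step}
Let $1\le i\le I$. Suppose a state of level $j+i$ has $\mu$ supported in $[-\Lambda_i,\Lambda_i]^d$, $|\mu|\ge\varrho_0/3$ and $U\le C_1\eps$. Then there is a state of level $j+i+1$ with $\mu'$ supported in $[-\Lambda_{i+1},\Lambda_{i+1}]^d$ and with
\[
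|\mu|-\frac{\varrho_0}{10I}\le|\mu'|\le|\mu|,\qquad U'\le U-\frac{\alpha_0\eps}{2}.
\]
\end{prop}

\begin{proof}
Prune the state and form $\cE$ and $\cE'$ as in Section \ref{sec:pattern}. By \eqref{source}, $\Prob(\cE)\ge\exp(-\psi M-C\eps R^d)$. Since $\eps$ is much smaller than $\beta$, the events in Lemmas \ref{near} and \ref{touch} have probability $o(\Prob(\cE))$. So \eqref{linegain} remains true, up to a factor $2$, for the part $\cE''$ of $\cE'$ in which the units are far from the lines and there are fewer than $\eta L$ contacts.

A member of $\cE''$ realizes a state $\mu'$ as in Lemma \ref{cut}. Let $x_1,x_2,\dots$ be the displacements between the terminals of its lines. Consider a line whose axis joins two given $\delta_1R$-boxes, and any two units taken from those boxes. By \eqref{lip}, the displacement of the new line differs from the displacement between the images of the two units by at most $C_K\delta_1R$. Summing over all lines, and using that $\tau$ is Lipschitz, gives
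\[
\sum_k\tau(x_k)\ge\eps R^d\big(\cI(\mu')-C_K\delta_1\big).
\]

Fix the state, and the terminals and gates of the lines, at a cost of $e^{o(R^d)}$. After closing these gates, the lines are distinct finite clusters which stay away from the occupied cubes. The probability that given disjoint connected subgraphs are all clusters is the product of the individual probabilities, multiplied by $(1-p)^{-1}$ for each contact. Summing over the subgraphs and using \eqref{tau}, we find that for some such state
\begin{align*}
\Prob(\cE'')&\le e^{C\eta L+o(R^d)}\prod_Q\pi_{j+i+1}(n'_Q)\prod_kW(x_k)\\
&\le\exp\big(-\psi M-R^dU'+C_K(\eta+\delta_1)\eps R^d\big).
\end{align*}
Comparing this with \eqref{source} and \eqref{linegain}, and allowing for the pruning, gives
\[
U'\le U-\alpha_0\eps+C_K(\eta+\delta_1)\eps+C\gamma .
\]
The constants $\eta$, $\delta_1$ and $\gamma$ were chosen small enough that this is at most $U-\alpha_0\eps/2$. The loss of mass comes from the pruning and from Lemma \ref{cut}.
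\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose the theorem is false, so that $X$ and $Y$ are almost surely quasi-isometric, and take $K$ from Lemma \ref{transfer}. The constants $C_1$ and $\alpha_0$ depend only on $d$, $p$ and $K$, so we may take $I=\lceil2C_1/\alpha_0\rceil$. Choose the remaining constants as in Section \ref{sec:pattern}, and let $R_0$ be large.

Start from the state of level $j+1$ with $|\mu|\ge\varrho_0/2$ and $U\le C_1\eps$, and apply Proposition \ref{step} $I$ times. The total mass stays at least $2\varrho_0/5$, so each application is allowed. The final state has $U\le C_1\eps-I\alpha_0\eps/2\le0$, which contradicts \eqref{floor}.
\end{proof}

\section{Future directions}

\subsection{The size of the distortion}
Our constants are chosen through several nested pigeonhole arguments. It would be interesting to know how fast the best quasi-isometry constant between balls of radius $n$ in $X$ and $Y$ grows with $n$.

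\subsection{Embeddings}
We used that a quasi-isometry is coarsely surjective in order to know that the image of a strand is again a strand. Our argument therefore does not decide whether $X$ admits a quasi-isometric embedding into $Y$.

\subsection{Other groups}
The proof uses $d\ge3$ at several points, and we make no claim here about the plane. Lemma \ref{transfer} uses only that multiplying a radius by $K$ multiplies the volume by a bounded factor. This suggests that Theorem \ref{main} should hold for all groups of polynomial growth of degree at least three. For groups of exponential growth the lemma breaks down, and a different idea would be needed.

\end{document}
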